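# A shorter proof that three-dimensional Ricci flow has finitely many surgeries

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We give a new proof of the following theorem. The terminology is that of [A, §2], and the initial manifold is any closed orientable 3-manifold.

**Theorem (Bamler).** *For every surgery model there is a continuous function $\delta:[0,\infty)\to(0,\infty)$ with the following property. A Ricci flow with surgery that has normalized initial conditions and is performed by $\delta(t)$-precise cutoff has only finitely many surgeries. Moreover, $|\mathrm{Rm}|<C/t$ for some $C$ and all sufficiently large $t$.*

**Previous work.** Perelman [P2] proved the curvature bound on the thick part. Bamler proved the theorem first under topological restrictions and then in general [III]. The published version [A–D] occupies about 300 pages. It is the only proof I know of, and recent work such as [Lo] takes it as an input.

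**What is new.** We keep Bamler's strategy. If the theorem fails, there are long thin compressible torus necks. They persist backward in time, and area estimates rule them out. The use of the universal cover, of 2-complexes, of large spheres and of self-covers of torus bundles is also his. We replace the four long parts of his argument.

1. Backward persistence follows from a point-picking argument for one volume ratio (§4). This replaces the estimates on local covers and on diameter growth (Results V–VII of [A]) and the successive refinements of solid tori in [D].
2. Guth's volume theorem [G] replaces the detailed decomposition of the thin part (§5).
3. The area of a 2-complex is bounded by moving its edges by curve shortening (§6). This replaces the existence and regularity theory for minimal complexes in [B]. The regularization by graphs comes from [AG, P3].
4. Compressing discs come from the coarea formula in a nonpositively curved model of the universal cover, supplied by Kapovich and Leeb [KL] (§7). This replaces the combinatorial analysis in [C].

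The theorems of Guth and Kapovich–Leeb are additional inputs, and neither concerns Ricci flow. Like Bamler, we use geometrization. From his series we use only the background stated in §2: the standard reduction to aspherical components, and Perelman's estimates adapted to the universal cover.

## 2. Background

### Reduction

By Kneser finiteness and finite extinction ([P3]; see [D, Proposition 4.5]), it suffices to treat a flow $M_t$, $t\ge t_*$, of connected, closed, orientable, irreducible, aspherical manifolds whose surgeries are all trivial. The group $\Gamma=\pi_1M_t$ is torsion-free and not cyclic.

A trivial surgery replaces a ball by a cap. The cap lies at the end of a long, almost cylindrical region of radius $O(\delta(t)\sqrt t)$, and we take $\delta(t)\to0$. Slices just before the surgery map to the new slice by $(1+o(1))$-Lipschitz homotopy equivalences, equal to the identity on the surviving part [A, §2.1].

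We have $\operatorname{scal}\ge-3/(2t)$. By Hamilton–Ivey pinching, after rescaling any length $a=o(\sqrt t)$ to $1$, bounded curvature implies $\sec\ge-o(1)$.

### Three scales

Tildes denote lifts to the universal cover. Define:

- $\rho(x,t)$, the supremum of $a\le\sqrt t$ such that $\sec\ge-a^{-2}$ on $B(x,t,a)$;
- $r(x,t)$, the supremum of $a\le\sqrt t/2$ such that $B(x,t,a)$ survives back to time $t-a^2$ with $|\mathrm{Rm}|\le a^{-2}$;
- $q(x,t)=\min\{r(x,t),\operatorname{inj}_{\widetilde M_t}(\tilde x)\}$.

On each slice, $\rho$ and $r$ are 1-Lipschitz and $q$ is continuous. Since $r=0$ on a new surgery cap, the theorem follows from
$$\liminf_{t\to\infty}\ \min_{M_t}\ q/\sqrt t>0.\tag{$*$}$$

### Perelman's estimates

For a suitable $\delta$ the following hold.

**(E1)** Given $\omega,A>0$ there is $c>0$ such that, for each $w>0$ and all sufficiently large $t$, the following holds. If $w\sqrt t\le a\le\rho(x,t)$ and $\operatorname{vol}B(\tilde x,t,a)\ge\omega a^3$, then $q\ge ca$ on $B(x,t,Aa)$.

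**(E2)** Given $\omega>0$ there is $c>0$ such that, for large $t$, $\operatorname{vol}B(\tilde x,t,\rho)\ge\omega\rho^3$ with $\rho=\rho(x,t)$ implies $q(x,t)\ge c\sqrt t$.

**(E3)** Suppose $t_i\to\infty$ and both $q(x_i,t_i)$ and $\operatorname{inj}_{M_{t_i}}(x_i)$ are at least $w\sqrt{t_i}$. Then the rescaled pointed slices subconverge to a finite-volume manifold of curvature $-1/4$ whose fundamental group injects into $\Gamma$.

Statement (E3) is the description of the thick part in [P2, §7]. Statement (E2) is [P2, 7.3] on the universal cover, which is Result III of [A].

For (E1), Result III first gives parabolic control near $x$. The curvature on $B(x,t,2Aa)$ is then bounded by Result II on the cover (that is, [P2, 6.3]) if $a/\sqrt t$ is small. It is bounded by the variant Result IV if $B(x,t,a)$ is collapsed, and by (E3) otherwise. Volume comparison and Result III at each point finish the deduction.

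### Late points

We say that a statement holds for **late** points if, for every $w>0$, it holds at all points with $q\ge w\sqrt t$ once $t$ is large enough. *The time threshold may depend on $w$. The constants in the statement may not.* When we say that a point constructed from a late point is late, we mean that its $w$ is bounded below in terms of the original $w$ and the constants at hand.

In a proof by contradiction, the $i$-th counterexample has $q\ge w_i\sqrt{t_i}$, and $t_i$ can be taken as large as we wish in terms of $i$ and $w_i$. We always do this, so that earlier statements about late points apply along the sequence.

We record four consequences of the estimates.

**(F1)** All points of $B(x,t,A\sqrt t)$ are late if $x$ is. Conversely, for large $t$, the function $q/\sqrt t$ is as small as we wish on this ball if it is sufficiently small at $x$.

**(F2)** If $x$ is late, then $q\ge c(A)q(x)$ on $B(x,Aq(x))$.

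**(F3)** There is $\varepsilon_0>0$ such that, for every $\eta>0$, each late point with $q\le\varepsilon_0\sqrt t$ lies on a noncontractible loop of length at most $\eta q$.

**(F4)** Let $r=r(x,t)$ and $s\in[t-r^2/10,t]$. The metrics at times $s$ and $t$ are 2-bilipschitz on $B(x,t,r)$, and $r(x,s)\ge r/2$. Also, $\min\{q(x,s),r\}$ is comparable to $q(x,t)$.

The first two follow from (E1). If (F3) failed, the universal covers would converge to hyperbolic space by (E3), and (E2) would give $q>\varepsilon_0\sqrt t$. Statement (F4) follows from the flow equation and the equivalence of lower volume and injectivity radius bounds under bounded curvature [CGT].

## 3. Torus necks

A **neck** of width $\ell\le\sqrt t$ with centre $x$ is an embedding $T^2\times(-100\ell,100\ell)\to M_t$, with $x$ on the central torus $T$, such that:

- $T^2$ is flat and has diameter at most $\ell$;
- the embedding distorts lengths by a factor at most $1.01$, and $|\mathrm{Rm}|\le\ell^{-2}$ on its image;
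- the kernel of $\pi_1T\to\Gamma$ is generated by a closed geodesic of flat length $\ell$, called the *meridian*.

We write $z$ for the interval coordinate.

**(N1)** *The torus $T$ bounds a $\pi_1$-injective solid torus $S$, and $\pi_1(M_t\setminus S)\to\Gamma$ is onto.*

Indeed, a compressible torus in an irreducible manifold bounds a solid torus or lies in a ball, and the image of $\pi_1T$ is infinite cyclic. Any loop can be pushed off the core of $S$.

**(N2)** *On $\{|z|\le50\ell\}$ we have $q\le\ell$. If $\ell\ge w\sqrt t$ and $t$ is large depending on $w$, then also $q\ge c\ell$ there, with $c$ universal.*

The lifted meridian is not contractible in the lifted neck, which gives the upper bound. The lower bound is (E1).

**(N3)** *Let a separating torus $T'$ lie inside a slab $T^2\times[a,b]$, and suppose neither side of $T'$ is contained in the slab. Then $T'$ divides the complement of the slab as the level tori do, and its inclusion in the slab is a $\pi_1$-isomorphism.*

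If both boundary tori were on one side of $T'$, the other side would lie in the slab. So $T'$ separates them, and projects to $T^2$ with degree $\pm1$.

**(N4)** *Let two necks of widths $\ell'\le\ell$ have centres at distance at most $20\ell$. Then $\ell'\ge0.9\ell$, and their tori divide the complement of the slab $\{|z|\le25\ell\}$ of the wider neck in the same way.*

The narrower meridian lies in the wider neck. If it were contractible there, coning in flat coordinates would contract it within its own neck. So it is a nonzero multiple of the wider meridian, and $\ell\le1.01^2\ell'$. Now (N3) applies.

**Lemma 1 (splitting).** *Let $(M_i,x_i)$ be closed orientable Riemannian 3-manifolds. On each ball of fixed radius about $x_i$, suppose that the curvature and its derivatives are bounded, that $\sec\ge-o(1)$, and that the volume tends to $0$. Suppose the Gromov–Hausdorff limit has at least two ends.*

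*Then $\mathrm{Rm}\to0$ on bounded balls, and there are **product regions** $T_i\times(-A_i,A_i)\subset M_i$ centred at $x_i$. Here $A_i\to\infty$, the $T_i$ are flat tori of bounded diameter, the length distortions tend to $1$, and the second fundamental forms of the level tori tend to $0$.*

*Proof.* The limit splits as $\mathbb R\times Y$ with $Y$ compact. Choose points $p_i^\pm$ tending slowly to the two ends, and put $b_i^\pm=d(\cdot,p_i^\pm)-d(x_i,p_i^\pm)$. On bounded balls, $\nabla^2b_i^\pm\le o(1)$ and $b_i^++b_i^-\to0$. In exponential charts the metrics subconverge smoothly, so $b_i^-$ subconverges there to a function with parallel unit gradient.

On any fixed ball, mollify $b_i^-$ at a fixed small scale using the exponential map. We obtain functions $z_i$ with
$$z_i-b_i^-\to0,\qquad|\nabla z_i|\to1,\qquad\nabla^2z_i,\ \nabla^3z_i\to0.$$
Let $T_i$ be the level component through $x_i$. It is closed because $Y$ is compact. Its gradient flow gives almost isometric product regions, whose lengths tend to infinity by a diagonal argument. Projecting short geodesics to $T_i$ bounds its intrinsic diameter. Its area tends to $0$.

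The Gauss curvature $K$ of $T_i$ is bounded in $C^1$, and $K\ge-o(1)$. By Gauss–Bonnet, $T_i$ is a torus for large $i$, so $K$ has mean zero. By Bishop–Gromov, a ball of fixed radius occupies a definite fraction of $T_i$. Hence $K\to0$ uniformly. The same holds on every level, so $\mathrm{Rm}\to0$.

Finally, solve $\Delta u=K$ with $u$ of mean zero. The Green's function estimate under curvature and diameter bounds gives $\|u\|_\infty\le C\|K\|_\infty\to0$. Multiplying the metric by $e^{2u}$ makes it flat. ∎

**Lemma 2 (finding necks).** *For every $D$ there is $\Lambda$ such that the following holds at late points $x$ with $q=q(x,t)\le\sqrt t/\Lambda$. Suppose a minimizing geodesic passes within $Dq$ of $x$, and its endpoints are at distance at least $\Lambda q$ from $x$. Then $x$ is the centre of a neck whose torus separates the endpoints.*

*Proof.* Take counterexamples with $\Lambda\to\infty$ and rescale so that $q=1$. By (F2), Shi's estimates and pinching, the universal covers subconverge smoothly to a complete manifold $X$ with $\sec\ge0$. The deck groups subconverge to a closed isometry group $H$, and $X/H$ contains a line. Hence $X=\mathbb R\times\Sigma$, with $H$ acting only on $\Sigma$.

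By (F3), some nontrivial deck transformation moves $\tilde x_i$ by $o(1)$. It has infinite order, so its orbit goes to infinity in steps of size $o(1)$. Thus $H$ has unbounded orbits. By Cohn-Vossen's inequality $\Sigma$ is flat, so it is a plane or a cylinder. If it were a plane, (E1) at a large scale $a$ would give $1=q\ge ca$, which is false. So $\Sigma$ is a cylinder and $\Sigma/H$ is compact.

Lemma 1 now gives product regions. They contain the short noncontractible loops, so the kernel of $\pi_1T_i\to\Gamma$ has rank at most one. Since the covers converge to $\mathbb R\times\Sigma$, the kernel has a generator whose length $\ell_i$ tends to the circumference of $\Sigma$. The lattice $\pi_1T_i$ also contains an independent vector of length $o(1)$, so $\operatorname{diam}T_i\le\ell_i$. We have found a neck. The geodesic crosses the product region and, being minimizing, does not return to $T_i$. ∎

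**Lemma 3 (sliding).** *There is $C_1$ with the following property. Let $\sigma$ be a path of late points with $q\le\sqrt t/C_1$, starting at the centre of a neck with torus $T$. Put
$$W=\bigcup_{y\in\sigma}B(y,C_1q(y)).$$
If neither side of $T$ is contained in $W$, then every point of $\sigma$ is the centre of a neck whose torus divides $M_t\setminus W$ as $T$ does.*

*Proof.* Suppose this holds at $y$, with width $\ell$, and let $y'\in\sigma$ be within $\ell$ of $y$. By (N2), $q(y')$ is comparable to $\ell$. A minimizing geodesic between points of $M_t\setminus W$ on opposite sides passes within $3\ell$ of $y'$. For large $C_1$, Lemma 2 and (N4) give the assertion at $y'$. The widths are bounded below, so finitely many steps cover $\sigma$. ∎

**Lemma 4 (enlarging).** *Consider a sequence of necks with late centres $(x_i,t_i)$ and widths $\ell_i=O(a_i)$, where $a_i=o(\sqrt{t_i})$. Rescale so that $a_i=1$. Suppose that $r$ is bounded below on each bounded ball, and that both sides of the central tori leave every bounded ball.*

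*Then Lemma 1 applies. Outside a bounded slab, a level torus at bounded distance divides $M_{t_i}$ as the given torus does. Every point at bounded distance is the centre of a neck, cut from the product region, of width between $0.9\ell_i$ and $1.1\ell_i$.*

*Proof.* Shi's estimates, pinching and (F3) verify the hypotheses of Lemma 1. By (N3), the given torus divides as claimed and carries the fundamental group of the product region. So the kernel for the product region has a generator of flat length at most $1.1\ell_i$. Its flat representative through $x_i$ lies in the given neck, so it has length at least $0.9\ell_i$. The diameter condition follows from (F3), as in Lemma 2. ∎

## 4. Necks persist backward in time

So far a neck of width $\ell$ is controlled only for a time comparable to $\ell^2$. We improve this to a definite fraction of $t$.

For a neck with centre $(x,t)$, let $v$ be the smaller of the volumes of the two sides of its torus, and put
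$$\Phi=\frac{v}{\operatorname{vol}B(x,t,r(x,t))}.$$
Large $\Phi$ forces two ends in a blow-up. Unlike a lower bound on length, this information passes to earlier times. Indeed, $t^{-3/2}\operatorname{vol}$ is nonincreasing on each side of a fixed surviving torus, including across surgeries.

**Lemma 5.** *There is $\Lambda\ge10$ with the following property. Consider a neck with late centre $(x,t)$, width $\ell$, $r=r(x,t)\le\sqrt t/\Lambda$ and $\Phi\ge\Lambda$. Then there is another neck, with centre $(x',t')$, such that
$$r'\le r/10,\qquad\Phi'\ge\Phi,\qquad t-2r^2\le t'\le t,\qquad d_{t'}(x,x')\le\Lambda r,$$
and one of the following holds:*

*(a) $t'=t$;*

*(b) $\ell'\ge\ell/2$, and for $s\in[t',t]$ the ball $B(x,s,r)$ is untouched by surgery and has $|\mathrm{Rm}|\le r^{-2}$.*

*Proof.* Take counterexamples with $\Lambda\to\infty$. Rescale so that $r=1$, and shift $t$ to time $0$. Put $\mu=\operatorname{vol}B(x,1)$, so that $v/\mu\to\infty$. We pass to subsequences freely.

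*Case 1: the infimum of $r$ over some fixed ball $B(x,A)$ tends to $0$.* Fix $\eta\le1/10$. Let $x'$ be a point nearest to $x$ with $r(x')=\eta$, and let $R=d(x,x')\in[0.9,A]$. On $B(x,R+\eta)$ we have $|\mathrm{Rm}|\le\eta^{-2}$, hence $\sec\ge-o(1)$. Bishop–Gromov for balls and annuli gives
$$\operatorname{vol}B(x,R+\eta)\le C_A\mu,\qquad\operatorname{vol}B(x',\eta)\le C_A\eta\mu,$$
with $C_A$ independent of $\eta$. Choose $\eta$ so that $C_A\eta\le1/2$.

Let $\sigma$ be a minimizing geodesic from $x$ to $x'$, and define $W$ as in Lemma 3. For $y\in\sigma$ we have $q(y)\le\eta+d(y,x')$, so $B(y,q(y))\subset B(x,R+\eta)$. By (F2) and volume comparison,
$$\operatorname{vol}B(y,5C_1q(y))\le C\operatorname{vol}B(y,q(y)).$$
Vitali's covering lemma gives $\operatorname{vol}W=O(\mu)=o(v)$. Lemma 3 now gives a neck at $x'$ with $v'\ge v-\operatorname{vol}W\ge v/2$. Thus $\Phi'\ge\Phi$, and (a) holds.

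*Case 2: $r$ is bounded below on every bounded ball.* Bounded balls have volume $O(\mu)$, so both sides of the torus leave every bounded ball. Lemma 4 gives product regions.

Put $s_j=-j/200$. Suppose that bounded balls survive on $[s_j,0]$ with $\mathrm{Rm}\to0$ there. This is true for $j=0$. Then bounded parts of the product regions are still almost isometric products at time $s_j$.

Suppose some $x'$ at bounded distance has $r(x',s_j)\le1/10$. Cut a neck at $(x',s_j)$ from the product region. It has $\ell'\ge0.9\ell$, and volume monotonicity gives
$$v'\ge(1-o(1))(v-O(\mu))\ge v/2.$$
In a flat product, a unit ball contains nine disjoint translates of any ball of radius $1/10$. So $\operatorname{vol}B(x',r')\le\mu/2$. Thus $\Phi'\ge\Phi$, and (b) holds provided $j\le400$.

Otherwise $r(\cdot,s_j)>1/10$ on every bounded ball. These balls then survive on $[s_{j+1},s_j]$ with uniform bounds on curvature, its derivatives and length distortion. At any sequence of times in this interval the limit is still collapsed and has two ends. Lemma 1 gives $\mathrm{Rm}\to0$ on $[s_{j+1},0]$, and we continue with $j+1$.

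We cannot reach $j=400$, since that would give $r(x,0)\ge\sqrt2$. ∎

**Lemma 6.** *No neck with late centre has both $r\le\sqrt t/\Lambda$ and $\Phi\ge\Lambda$.*

*Proof.* Start with such a neck, with $q\ge w\sqrt t$, and iterate Lemma 5. This gives centres $(x_k,t_k)$, widths $\ell_k$ and radii $r_k\le10^{-k}r_0$, with $t_k\ge t_0/2$. Each centre is late, by (F1) in case (a) and by (N2) in case (b). So any prescribed number of steps is possible if $t_0$ is large enough in terms of that number and $w$. We bound the number of steps in terms of $w$ alone, which is a contradiction.

If the first $k$ steps have type (b), then $\ell_k/r_k\ge5^kw$. But $\ell_k/r_k$ is bounded, by (N2). Hence some step $j\to j+1$, with $j$ bounded in terms of $w$, has type (a).

For $k>j$ we then have
$$t_k\ge t_j-2\sum_{m>j}r_m^2\ge t_j-r_j^2/10.$$
By (F4), the fixed point $x_j$ has $r\ge r_j/2$ and $q\ge c(w)\sqrt{t_0}$ throughout these times.

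In a step of type (b) with $k>j$, the curvature is therefore at most $r_k^{-2}$ on the $r_k$-balls about both $x_j$ and $x_k$. Perelman's distance estimate [P1, Lemma 8.3(b)] gives
$$\frac{d}{ds}d_s(x_j,x_k)\ge-\frac7{r_k}.$$
This distance does not jump down at a surgery. Indeed, $r_k\gg\delta(t)\sqrt t$, so neither point lies in a cap or its long cylinder, and a minimizing geodesic between them avoids the caps.

For either type of step it follows that
$$d_{t_{k+1}}(x_j,x_{k+1})\le d_{t_k}(x_j,x_k)+(\Lambda+14)r_k.$$
Summing gives $d_{t_k}(x_j,x_k)\le C\sqrt{t_k}$. By (F1), $r_k\ge c'(w)\sqrt{t_0}$, with $c'(w)$ independent of $k$. This bounds $k$. ∎

Call a neck an **$N$-neck** if its width is at most $\sqrt t/N$ and both sides of its torus contain points at distance at least $N\sqrt t$ from the centre.

**Proposition 7.** *There is $c_0>0$ such that every late centre of a $1$-neck has $r\ge c_0\sqrt t$.*

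*Proof.* Otherwise take centres $x_i$ with $r(x_i)=o(\sqrt{t_i})$. Choose $A_i\to\infty$ with $A_ir(x_i)=o(\sqrt{t_i})$. The usual point-picking argument, which terminates by (F1), gives $y_i\in B(x_i,2A_ir(x_i))$ with $r(y_i)\le r(x_i)$ and
$$r\ge r(y_i)/2\quad\text{on }B(y_i,A_ir(y_i)).$$
Along a minimizing geodesic from $x_i$ to $y_i$ we have $q\le r=o(\sqrt{t_i})$. So Lemma 3 slides the neck to $y_i$, and both sides still reach distance $\sqrt{t_i}/2$. Lemma 4 at scale $r(y_i)$ gives arbitrarily long product regions. Hence $\Phi\to\infty$, contradicting Lemma 6. ∎

**Proposition 8 (persistence).** *Put $\tau=c_0^2/10$. For every $N\ge1$ there is $N'$ such that, if $(x,t)$ is a late centre of an $N'$-neck, then:*

1. *every point of $B(x,t,N\sqrt t)$ is a late centre of an $N$-neck and has $r\ge c_0\sqrt t$;*
2. *$(x,(1-\tau)t)$ is a late centre of an $N$-neck.*

*Proof.* For large $N'$, (F1) makes $q/\sqrt t$ as small as we wish on the ball. Apply Lemma 3 along radial geodesics, then (N2) and Proposition 7. This proves (1).

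For (2), use (1) with $10N$ in place of $N$, and put $s=(1-\tau)t$. By (F4), the metrics at times $s$ and $t$ are 2-bilipschitz on $B(x,t,10N\sqrt t)$, and $q(x,s)$ is comparable to the original width $\ell$. At time $s$ the original torus has diameter at most $3\ell$ and separates two points at distance at least $N\sqrt t$ from $x$. Apply Lemma 2 to a minimizing geodesic between them. ∎

## 5. Long necks exist if $(*)$ fails

**Lemma 9.** *Given $c>0$ and $N\ge2$ there is $w>0$ such that the following holds for large $t$. Suppose $q(x)\ge c\sqrt t$ and $q(y)\le w\sqrt t$. Then a minimizing geodesic from $x$ to $y$ passes through the centre $x'$ of an $N$-neck separating $x$ from $y$. Both $x$ and $y$ are at distance at least $N\sqrt t$ from $x'$. Moreover, $q\ge w\sqrt t$ along the geodesic from $x$ to distance $\sqrt t$ beyond $x'$.*

*Proof.* Let $x'$ be the first point with $q=\varepsilon\sqrt t$. Choose first $\varepsilon$ and then $w$ small. The distance bounds and the last assertion follow from (F1). Now apply Lemma 2 and (N2). ∎

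To find $x$ we use Guth's theorem [G, Corollary 3]: *there is $\delta_3>0$ such that, for every $R>0$, the universal cover of any closed aspherical Riemannian 3-manifold contains an $R$-ball of volume at least $\delta_3R^3$.*

**Lemma 10.** *There is $c_1>0$ such that, for large $t$, some point with $q\ge c_1\sqrt t$ lies outside all solid tori bounded by necks of width less than $c_1\sqrt t$.*

*Proof.* Fix a small $\omega>0$. By (E2), choose $c_1$ so that
$$\operatorname{vol}B(\tilde y,\rho(y))<\omega\rho(y)^3\quad\text{for all }y\notin G:=\{q\ge c_1\sqrt t\}.\tag{1}$$
By (N2), $G$ misses the middle halves of the necks in question. Suppose their solid tori cover $G$. Take a minimal finite subcover $S_1,\dots,S_m$, allowing $m=0$, and let $\ell_j$ be the widths.

No two centres are as close as in (N4). Otherwise, outside the slab, the two solid tori would be equal or complementary. The first possibility contradicts minimality. The second would make $\Gamma$ cyclic, by (N1). So the boundary tori have disjoint collars. For the same two reasons, no two $S_j$ are nested or cover $M_t$. Hence the $S_j$ are disjoint.

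A lifted neck is noncollapsed at scales up to its width. So (1) gives $\ell_j\le C\omega^{1/3}\rho$ at its centre, and $\rho$ is almost constant on the neck.

Each flat boundary torus $(S^1\times\mathbb R)/\mathbb Z$ bounds a flat solid torus $(D^2\times\mathbb R)/\mathbb Z$ with the same meridian. Put this metric on $S_j$, and redefine $\rho$ on $S_j$ to be its value at the centre of the neck. Then multiply the whole metric by $\rho^{-2}$. Call the result $\hat g$.

Consider a $\hat g$-ball of radius $1/100$ in the universal cover. It lies in the ball of radius $1/50$ about some $\tilde y$ outside the lifted solid tori. A path across a lifted solid torus can be replaced by a boundary path at most twice as long. So the part of the ball outside the solid tori lies in the original ball $B(\tilde y,\rho(y)/10)$. Radial reflection maps the remaining part injectively into the outer collars, inside $B(\tilde y,\rho(y)/2)$, and shrinks volume by at most a bounded factor.

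By (1), the ball has $\hat g$-volume at most $C\omega$. After smoothing $\hat g$, this contradicts Guth's theorem for small $\omega$. ∎

If $(*)$ fails, Lemmas 9 and 10 give the following: *for every $N$ there are $w>0$ and $N$-necks at arbitrarily large times whose centres have $q\ge w\sqrt t$.*

## 6. Two area estimates

The first is the disc inequality of Hamilton [H] and Perelman [P3], with a small Euclidean factor added.

**Lemma 11.** *On a time interval without surgeries, suppose $|\mathrm{Rm}|\le K$. Let $\gamma_t$ be a smooth family of embedded contractible loops in $M_t\times\mathbb R^m$ whose Euclidean components have norm at most $\varepsilon$. Let $\kappa$ be the curvature vector and $\alpha(t)$ the least area of a spanning disc. Then, in the sense of forward difference quotients,
$$\alpha'\le\frac{3}{4t}\alpha-2\pi+\int_{\gamma_t}|(\partial_t\gamma)^\perp-\kappa|\,ds+CK\varepsilon\operatorname{length}(\gamma_t).$$*

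*Proof.* There is a least-area disc $\Sigma$, which is a branched minimal immersion smooth up to the boundary [Mo, HH]. Let $\nu$ be its outward conormal. First variation gives
$$\alpha'\le-\int_\Sigma\operatorname{tr}_\Sigma\mathrm{Ric}+\int_{\gamma_t}\langle\partial_t\gamma,\nu\rangle.$$
The Gauss equation and Gauss–Bonnet, in which branch points have the favourable sign, give
$$\int_\Sigma\sec(T\Sigma)\ge2\pi+\int_{\gamma_t}\langle\kappa,\nu\rangle.$$
For planes tangent to $M_t$ we have $\operatorname{tr}_\Sigma\mathrm{Ric}=\frac12\operatorname{scal}+\sec(T\Sigma)$. In general, diagonalizing the projection to $TM_t$ shows that the error is at most $CK|\nabla^\Sigma\zeta|^2$, where $\zeta$ is the Euclidean component. Since $\zeta$ is harmonic,
$$\int_\Sigma|\nabla\zeta|^2=\int_{\gamma_t}\zeta\cdot\partial_\nu\zeta\le\varepsilon\operatorname{length}(\gamma_t).$$
Now use $\operatorname{scal}\ge-3/(2t)$. ∎

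Let $\gamma$ be a fixed, immersed, contractible loop in $M_t$ that survives with total curvature at most $\pi$. Apply Lemma 11 to $\theta\mapsto(\gamma(\theta),\varepsilon e^{i\theta})$, integrate, and let $\varepsilon\to0$. Surgeries do not increase the least spanning area $\alpha$. Therefore
$$t^{-3/4}\alpha(t)+4\pi t^{1/4}\quad\text{is nonincreasing.}\tag{2}$$

Fix a triangulated slice $M^*$. Let $V$ be its 2-skeleton, with $n$ triangles. Let $\mathcal A(t)$ be the infimal area of Lipschitz maps $V\to M_t$ that induce an isomorphism on $\pi_1$.

**Proposition 12.** *We have $\mathcal A(t)<(4\pi n+1)t$ for large $t$. The same holds, with the same $V$, for the lifted flow on any fixed finite cover whose fundamental group is isomorphic to $\pi_1V$.*

*Proof.* We show that $t^{-3/4}\mathcal A(t)-4\pi nt^{1/4}$ is nonincreasing. Surgeries do not increase $\mathcal A$, so consider an interval $[t_0,t_1]$ without them. Take a competitor $f$ at time $t_0$. At arbitrarily small cost in area, make it smooth on each edge and constant near the endpoints of the edge.

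Realize $V$ linearly in the unit ball of some $\mathbb R^m$, and consider the graph $y\mapsto(f(y),\varepsilon y)$. Move each edge of this graph by curve shortening with fixed endpoints. If $\xi$ is Euclidean arclength along the scaled edge, the $M_t$-component $c$ solves
$$\partial_tc=\frac{\nabla_\xi c_\xi}{1+|c_\xi|^2}.$$

This equation has a smooth solution on all of $[t_0,t_1]$. Indeed, $u=|c_\xi|^2$ satisfies
$$u_t\le\Big(\frac{u_\xi}{1+u}\Big)_\xi+CKu,$$
and $u_\xi=0$ at the endpoints because $\partial_tc=0$ there. So $u$ is bounded. After embedding $M_t$ in a Euclidean space, each component of $c$ solves a scalar uniformly parabolic equation in one space variable with bounded right side. Its derivative is Hölder continuous, by De Giorgi–Nash applied to the differentiated equation. Schauder estimates give the higher bounds [LSU].

The edge lengths satisfy $L'\le CKL$, so they are bounded independently of $\varepsilon\le1$. The boundary of each triangle stays embedded, since its Euclidean projection is embedded.

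Round off the three corners, smoothly in $t$. For example, if the two edges are $\gamma_1,\gamma_2$ in a product chart centred at a vertex, map a rounded corner of the quadrant by $(a,b)\mapsto\gamma_1(a)+\gamma_2(b)$. As the rounding scale tends to zero, each corner contributes at most $\pi$ to the integral in Lemma 11. The edges contribute nothing. So the least spanning area of each triangle satisfies, in integrated form,
$$\alpha'\le\frac3{4t}\alpha+\pi+O(\varepsilon).$$

At time $t_1$, project almost minimizing discs to $M_{t_1}$. They fit together to a map of $V$ that induces the same homomorphism as $f$. Sum over the triangles and let $\varepsilon\to0$. The argument is unchanged on a finite cover. ∎

## 7. Proof of $(*)$ when no finite cover is a torus bundle

Assume that $M^*$ is not finitely covered by a $T^2$-bundle over $S^1$. For a deck transformation $h$, put $|h|=\lim d(y,h^ky)/k$. Then $d(y,h^ky)\ge|k|\,|h|$ for all integers $k$.

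We use [KL, Theorem 1.1]: *the universal cover of a closed non-geometric Haken 3-manifold is bilipschitz homeomorphic to that of a closed nonpositively curved 3-manifold, by a map preserving the geometric decompositions.*

**Lemma 13.** *The cover $\widetilde M^*$ is bilipschitz homeomorphic to a Hadamard manifold, and $\inf_{h\ne1}|h|>0$.*

*Proof.* We may change the metric and pass to finite covers. Both claims are clear for nonpositively curved manifolds. By geometrization, two cases remain.

For $\widetilde{SL}_2$ geometry, we may assume that $M^*$ is a circle bundle over a closed hyperbolic surface. The model metric
$$(dx^2+dy^2)/y^2+(dz+dx/y)^2$$
is bilipschitz to the product metric on $\mathbb H^2\times\mathbb R$. A nontrivial deck transformation either projects to a nontrivial element of the surface group, or translates $z$ by a nonzero multiple of the fibre length. Both claims follow.

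In the non-geometric case, [KL] gives the first claim. It also shows that lifted pieces are undistorted, since their nonpositively curved counterparts can be taken convex. If $h$ translates along the tree dual to the decomposition, then $|h|$ is at least the minimal distance between walls. Otherwise $h^2$ preserves a lifted piece. Each of the finitely many pieces has a nonpositively curved metric with totally geodesic boundary [Le], and this bounds $|h^2|$ from below. ∎

**Lemma 14.** *There is $C_*$ such that the following holds for large $t$. Let $S\subset M_t$ be a $\pi_1$-injective solid torus, $\widetilde S$ a component of its preimage, and $Q\subset\widetilde M_t$ a compact set. Then some smooth map $u:S^2\to\widetilde M_t\setminus Q$ has winding number $\pm1$ about every point of $Q$ and satisfies
$$\operatorname{area}\big(u|_{u^{-1}(\widetilde S)}\big)\le C_*t.$$*

*Proof.* Take $f:V\to M_t$ from Proposition 12. Let $\mathrm{pr}$ retract each 3-simplex, minus its barycentre, radially onto its boundary. Put $F=f\circ\mathrm{pr}$ and $J=|\Lambda^2dF|$. At distance $s$ from a barycentre, $J\le Cs^{-2}(\operatorname{Jac}f)\circ\mathrm{pr}$. Integration in polar coordinates gives
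$$\int_{M^*}J\le C\operatorname{area}f.$$

The lift $\widetilde F$ is equivariant under the isomorphism $f_*$. Let $h$ correspond to a generator of the stabilizer of $\widetilde S$. Then $\widetilde F^{-1}(\widetilde S)=\bigsqcup_kh^kE$, where $E$ is bounded and projects injectively to $M^*$. Hence $\int_EJ\le C\operatorname{area}f$.

Identify $\widetilde M^*$ with a Hadamard manifold, and let $B_R$ be the balls about a fixed point. By Lemma 13, $B_R$ meets at most $CR+O(1)$ of the sets $h^kE$. Here $C$ is independent of $h$, $f$ and $S$, although the $O(1)$ term is not.

For almost every $R$, the map $u_R=\widetilde F|_{\partial B_R}$ is a Lipschitz sphere. The coarea formula gives
$$\int_{R/2}^R\operatorname{area}\big(u_{R'}|_{u_{R'}^{-1}(\widetilde S)}\big)\,dR'\le(CR+O(1))\operatorname{area}f.$$
So there are arbitrarily large radii at which the integrand is at most $Ct$.

By asphericity, $f$ extends to a homotopy equivalence $M^*\to M_t$. Its lift is proper, has degree $\pm1$, and is homotopic to $\widetilde F$ with bounded tracks. So for large $R$, the sphere $u_R$ avoids $Q$ and has the required winding number. Finally, approximate it by smooth maps, uniformly and in $W^{1,2}$. The area in the closed set $\widetilde S$ is upper semicontinuous under this approximation. ∎

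Suppose now that $(*)$ fails. Choose $k$ so that $L=(1-\tau)^{-k}$ satisfies
$$4\pi(L^{1/4}-1)>C_*+1.\tag{3}$$

**A persistent neck.** Let $N\to\infty$. By §5 and $k$ applications of Proposition 8, there are arbitrarily large times $s$ and balls $B(x,s,N\sqrt s)$ consisting of late centres of $N$-necks. These balls survive until time $Ls$, with $r\ge c_0\sqrt s/2$ throughout. Rescale so that $s=1$.

Let $S$ be the solid torus of the neck at $x$. For $1\le j\le N$, choose $x_j\in S$ at distance $j/2$ from $x$. Apply Lemma 4 at each $x_j$ with scale $a=N^{-1/4}$. For large $N$ this gives disjoint, almost isometric slabs
$$Z_j\cong T^2\times[-a,a]\subset S.$$
Their level tori are 2-bilipschitz to flat tori, have diameter $o(1)$, and have second fundamental form at most $1/a$.

By (N1), each level torus bounds a $\pi_1$-injective solid torus. This solid torus cannot contain $M_1\setminus S$, so it lies in $S$. Choose a lift of each $Z_j$ in $\widetilde S$. Let $Q$ be a compact set containing meridian discs of all the corresponding lifted solid tori, and take $u$ from Lemma 14.

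**A short loop bounding a small disc.** Some lifted slab contains at most $C_*/N$ of the area of $u$. By the coarea formula, it has a level cylinder $\widetilde T'$, transverse to $u$, such that the curves $u^{-1}(\widetilde T')$ have total image length at most
$$\frac{2C_*}{Na}=2C_*N^{-3/4}.$$

Let $\widetilde S'\cong D^2\times\mathbb R$ be the region bounded by $\widetilde T'$. The meridian disc in $Q$ cuts it into two halves, and $u$ has intersection number $\pm1$ with the core of either half. This number is the sum of the winding numbers of the curves on that half of $\widetilde T'$. So some curve is essential in $\widetilde T'$.

Choose an innermost essential curve $\beta$. It bounds a disc in $S^2$ containing no other essential curve. Cut this disc along the outermost inessential curves, and fill those in $\widetilde T'$. The Euclidean isoperimetric inequality shows that this adds area $o(1)$. The resulting disc lies on one side of $\widetilde T'$. That side is $\widetilde S'$, because $u(\beta)$ links the core. So the disc has area at most $C_*+o(1)$.

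Project to $M_1$, and let $\gamma$ be a shortest loop in the level torus freely homotopic to the boundary of this disc. Straight-line homotopies in the flat torus cost area $o(1)$. Thus $\gamma$ is a smooth immersed loop with
$$\operatorname{length}\gamma\le2C_*N^{-3/4},\qquad|\kappa|\le N^{1/4},\qquad\alpha(1)\le C_*+1.$$

**The contradiction.** On $[1,L]$, both $\mathrm{Rm}$ and $\nabla\mathrm{Rm}$ are bounded along $\gamma$ independently of $N$. So the metric and connection change by bounded amounts, and the total curvature of $\gamma$ stays $O(N^{-1/2})$. For large $N$, (2) gives
$$4\pi L^{1/4}\le C_*+1+4\pi,$$
contradicting (3). ∎

## 8. Proof of $(*)$ when a finite cover is a torus bundle

Now $\Gamma$ has a finite-index subgroup $G=\mathbb Z^2\rtimes\mathbb Z$ with monodromy in $SL_2(\mathbb Z)$. We first record two topological facts.

**Self-covers.** *For an odd prime $p$, the subgroup $p\mathbb Z^2\rtimes\mathbb Z$ is isomorphic to $G$. In the corresponding cover, the preimage of any embedded loop has at least $p/2$ components.*

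Indeed, $G$ acts on the $p^2$ cosets by affine maps of $\mathbb F_p^2$ with determinant one. If the linear part has eigenvalue $1$, the map is a unipotent $3\times3$ matrix and has order dividing $p$. Otherwise it is conjugate to its linear part, whose order divides $p-1$, $p+1$ or $2p$. So every cycle has length at most $2p$.

**Intersections.** *If $f:V\to M_t$ induces an isomorphism on $\pi_1$, then $f(V)$ meets every noncontractible loop.*

Extend $f$ to a homotopy equivalence and lift it. At a point outside $\tilde f(\widetilde V)$, some 3-simplex has nonzero local degree. This degree is constant along a path avoiding $\tilde f(\widetilde V)$, so such a path stays in the compact image of that simplex. But the full lift of a noncontractible loop is unbounded.

Fix the cover $\widehat M_t\to M_t$ with group $7\mathbb Z^2\rtimes\mathbb Z\cong G$. The preimage of every solid torus in $M_t$ has at least three components. Suppose that $(*)$ fails along $t_i\to\infty$, and rescale so that $t_i=1$. We find a place where $\widehat M$ collapses to a surface.

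**A tripod.** Take $x$ from Lemma 10. Apply Lemma 9 to $x$ and a point where $q\to0$. Choose $N>1/c_1$ so large that the central tori of $N$-necks lift to tori of diameter less than $1/100$ in $\widehat M$. The solid torus $S$ of the resulting neck does not contain $x$. Let $y_0\in S$ be the point of the geodesic at distance $1$ beyond the centre. We have $q\ge w$ along the segment from $x$ to $y_0$.

Choose lifts $y_1,y_2,y_3\in\widehat M$ of $y_0$ in distinct components $S_1,S_2,S_3$ of the preimage of $S$. Let $\sigma$ be a minimizing geodesic from $y_1$ to $y_2$, and let $o\in\sigma$ be nearest to $y_3$.

A minimizing geodesic with both ends outside one of these solid tori enters it to depth at most $1/100$. So $d(o,y_3)\ge1/2$. Also $d(o,y_j)\ge1/2$ for $j=1,2$, since otherwise a point of $\sigma\cap\partial S_j$ would be nearer to $y_3$ than $o$ is.

We claim that $q$ is bounded below at the projection $\bar o$ of $o$. Otherwise Lemma 9 gives an $N$-neck of width less than $w$ that separates $x$ from $\bar o$ and has centre at distance at least $N$ from $\bar o$. By Lemma 10, its solid torus contains $\bar o$ and not $x$. By (N2), its boundary misses the segment from $x$ to $y_0$, so the solid torus does not contain $y_0$ either. Then $\sigma$ goes deep into a lift of this solid torus while both its ends lie outside. This is impossible, and the claim follows.

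**A surface.** By (F1), the manifolds $(\widehat M,o)$ have bounded curvature and noncollapsed universal covers on bounded balls. A subsequential limit $X$ contains a tripod, formed from $\sigma$ and a segment from $o$ toward $y_3$. So $\dim X\ge2$. Since $\Gamma$ is virtually solvable, (E3) excludes dimension three.

Thus $\dim X=2$. By Fukaya's fibration theorem [F, CFG], over a small disc $D$ in the regular part of $X$ there are 2-Lipschitz circle bundles $U_i\to D$, where $U_i\subset\widehat M$ contains a ball of fixed radius. The centre of this ball lies on a noncontractible loop of length $o(1)$, because $\widehat M$ collapses and its universal cover does not. This loop is homotopic to a multiple of the fibre. So the fibres are noncontractible.

**The contradiction.** Let $V$ now be the 2-skeleton of a triangulation of $\widehat M$, with $n$ triangles. Fix an odd prime $p$ and pass to the corresponding self-cover of $\widehat M$. For large $i$, Proposition 12 gives a $\pi_1$-isomorphic map of $V$ into this cover with area less than $4\pi n+1$.

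Each fibre over $D$ lifts to at least $p/2$ disjoint noncontractible loops, and the image of $V$ meets all of them. Projecting to $D$ and applying the area formula gives
$$\frac p2\operatorname{area}(D)\le4(4\pi n+1).$$
Neither $D$ nor $n$ depends on $p$, so this fails for large $p$. Hence $(*)$ holds in this case too, and the theorem is proved. ∎

## References

[III] R. Bamler, *Long-time analysis of 3 dimensional Ricci flow III*, arXiv:1310.4483. Parts I and II are arXiv:1112.5125 and arXiv:1210.1845.

[A–D] R. Bamler, *Long-time behavior of 3-dimensional Ricci flow*, Introduction and Parts A, B, C, D, Geom. Topol. 22 (2018), 757–1068. Results I–VII are listed in the introduction of Part A.

[AG] S. Altschuler and M. Grayson, *Shortening space curves and flow through singularities*, J. Differential Geom. 35 (1992).

[CFG] J. Cheeger, K. Fukaya and M. Gromov, *Nilpotent structures and invariant metrics on collapsed manifolds*, J. Amer. Math. Soc. 5 (1992).

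[CGT] J. Cheeger, M. Gromov and M. Taylor, *Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds*, J. Differential Geom. 17 (1982).

[F] K. Fukaya, *A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters*, J. Differential Geom. 28 (1988).

[G] L. Guth, *Volumes of balls in large Riemannian manifolds*, Ann. of Math. 173 (2011).

[H] R. Hamilton, *Non-singular solutions of the Ricci flow on three-manifolds*, Comm. Anal. Geom. 7 (1999).

[HH] E. Heinz and S. Hildebrandt, *Some remarks on minimal surfaces in Riemannian manifolds*, Comm. Pure Appl. Math. 23 (1970).

[KL] M. Kapovich and B. Leeb, *3-manifold groups and nonpositive curvature*, Geom. Funct. Anal. 8 (1998), 841–852.

[Le] B. Leeb, *3-manifolds with(out) metrics of nonpositive curvature*, Invent. Math. 122 (1995).

[Lo] J. Lott, *Under Ricci flow, a 3-torus goes flat*, arXiv:2608.30027.

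[LSU] O. Ladyzhenskaya, V. Solonnikov and N. Ural'tseva, *Linear and Quasi-linear Equations of Parabolic Type*, AMS, 1968.

[Mo] C. Morrey, *The problem of Plateau on a Riemannian manifold*, Ann. of Math. 49 (1948).

[P1] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.

[P2] G. Perelman, *Ricci flow with surgery on three-manifolds*, arXiv:math/0303109.

[P3] G. Perelman, *Finite extinction time for the solutions to the Ricci flow on certain three-manifolds*, arXiv:math/0307245.
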